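\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1.04in]{geometry}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Open question}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\gain}{\operatorname{gain}}

\begin{document}

\title{Temporal Graphs of Large Average Degree Admit Long Journeys}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a graph with $n$ vertices and average degree $d$ whose edges carry distinct time labels. A \emph{journey}, or increasing path, visits no vertex twice and meets its labels in increasing order. In 1971, Chv\'atal and Koml\'os~\cite{CK71} asked how long a journey must exist when $G$ is complete. For arbitrary graphs, R\"odl~\cite{Rodl73} proved in 1973 that length $\Omega(\sqrt d)$ can be guaranteed. Buci\'c et al.~\cite{BKPSTW20} obtained a nearly linear bound when $d$ is not too small compared with $n$, and left open whether $\sqrt d$ can be improved in general. In this paper, we show that a journey of length $\Omega(d/\log^3 d)$ always exists, whatever the number of vertices. This is optimal up to the logarithmic factor. For complete graphs we obtain $\Omega(n/\log^{3/2} n)$, improving on the bound $n/2^{O(\sqrt{\log n\log\log n})}$ of~\cite{BKPSTW20}.
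\end{abstract}

\section{Introduction}
\label{sec:intro}

In a temporal graph, each edge is available at prescribed times, and a path can be followed only if it respects these times. Such paths are called \emph{journeys}. Since the work of Kempe, Kleinberg, and Kumar~\cite{KKK02}, much effort has gone into finding out which elementary facts about paths remain true for journeys. One example is the existence of sparse connected spanning subgraphs. Casteigts, Peters, and Schoeters~\cite{CPS21} proved that $O(n\log n)$ edges suffice to keep a temporal clique connected, and Balig\'acs~\cite{Bal26} recently reduced this to $O(n)$. The present paper deals with another elementary fact: a graph of average degree $d$ contains a path of length $\Omega(d)$. Its temporal counterpart has been studied for more than fifty years under the name of increasing (or monotone) paths in edge-ordered graphs.

\subsection{Long Journeys and Related Work}

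Chv\'atal and Koml\'os~\cite{CK71} asked for the largest $L$ such that every ordering of the edges of $K_n$ contains an increasing path of length $L$. Graham and Kleitman~\cite{GK73} showed that the answer lies between $\Omega(\sqrt n)$ and $3n/4$, and Calderbank, Chung, and Sturtevant~\cite{CCS84} lowered the upper bound to $(1/2+o(1))n$. If vertices may be repeated, the problem is well understood: every edge-ordered graph of average degree $d$ has an increasing trail of length at least $d$~\cite{GK73}. The difficulty is thus to avoid the vertices already visited.

For an arbitrary graph of average degree $d$, R\"odl~\cite{Rodl73} proved that there is a journey of length $(1-o(1))\sqrt d$. The later general bounds depend on the number $n$ of vertices. Milans~\cite{Mil17} introduced height tables and improved R\"odl's bound in dense graphs, reaching $\Omega((n/\log n)^{2/3})$ in $K_n$. Buci\'c, Kwan, Pokrovskiy, Sudakov, Tran, and Wagner~\cite{BKPSTW20} combined height tables with the extraction of almost regular subgraphs, and found journeys of length
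\begin{equation}
\label{eq:known}
d\big/2^{O(\sqrt{\log d\,\log\log n})}.
\end{equation}
Theirs is the closest earlier work, and it gives $n^{1-o(1)}$ in $K_n$. However, \eqref{eq:known} gives nothing when $d\le\log n$, and they left open whether $\sqrt d$ can be improved when $d$ is very small compared with $n$. Better bounds are known for particular sparse graphs, such as hypercubes and random graphs~\cite{DMPRT16,BKPSTW20}. In terms of the average degree alone, to our knowledge, the gap between $\sqrt d$ and $d$ has not narrowed since 1973.

\subsection{Contributions}

We close this gap up to a logarithmic factor. We prove that every edge-ordered graph of average degree $d\ge 2$ has a journey of length $\Omega(d/\log^3 d)$, with no assumption on its order or its maximum degree (Theorem~\ref{th:sparse}). Disjoint copies of $K_{d+1}$ show that one cannot ask for more than $d$. Equivalently, an edge-ordered graph with no journey of length $\ell$ has $O(n\ell\log^3\ell)$ edges, where R\"odl's theorem gives $O(n\ell^2)$.

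We then prove a second bound, $\Omega(d/(\log n\sqrt{\log d}))$, which is stronger in dense graphs (Theorem~\ref{th:dense}). For the original question of Chv\'atal and Koml\'os it gives $\Omega(n/\log^{3/2}n)$. We do not determine the exact power of the logarithm in either setting.

Our approach resembles the method of \emph{partial} and \emph{layered delegations} that Casteigts, Peters, and Schoeters~\cite{CPS21} designed for spanners. In their work, vertices that meet hand over part of their task to one another. Each hand-over makes some neighbours unusable, and this damage is kept logarithmic by arranging the edges of each vertex in layers of doubling length. In our setting, each vertex holds probability distributions over journeys that end at it, and when an edge appears, its endpoints delegate part of these journeys to each other. A neighbour is now unusable for a journey that has already visited it. The damage is again controlled by layers of doubling length, but the accounting is different from that of~\cite{CPS21}: it follows the entropy of each prefix of the journeys separately. The proofs use neither height tables nor regular subgraphs, and are self-contained apart from basic properties of entropy.

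Section~\ref{sec:prelim} gives the model and recalls the classical pedestrian technique. Section~\ref{sec:delegation} defines delegations and shows that they can be made to spread out all prefixes simultaneously. Section~\ref{sec:layers} adds the layers and proves the bound for arbitrary graphs. Section~\ref{sec:thrifty} introduces a more selective delegation and proves the bound for dense graphs. Sections~\ref{sec:open} and~\ref{sec:conclusion} contain open questions and final remarks.

\section{Definitions and Basic Results}
\label{sec:prelim}

\subsection{Model and Definitions}

Throughout, $G=(V,E)$ is a finite undirected graph without loops or parallel edges. It has $n$ vertices, $m$ edges, and average degree $d=2m/n\ge 2$. The set of neighbours of $v$ is $N(v)$. A \emph{temporal graph} $\G=(G,\lambda)$ gives each edge $e$ a non-empty set $\lambda(e)$ of integer labels. As in~\cite{CPS21}, it is \emph{simple} if each edge has one label and adjacent edges have different labels. Every edge-ordered graph is of this kind.

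A \emph{journey} in a simple temporal graph is a sequence $(v_0,\dots,v_r)$ of distinct vertices, with $r\ge0$, such that the pairs $\{v_{i-1},v_i\}$ are edges whose labels increase with $i$. Its \emph{length} is $r$. We denote by $L$ the largest length of a journey in $\G$.

For finite sequences $z$ and $P$, we write $z\preceq P$ if $z$ is a prefix of $P$ (possibly $P$ itself), and $|z|$ for the number of entries of $z$. For a finitely supported measure $\mu$ on sequences, we put
\[
\mu[z]=\sum_{P\succeq z}\mu(P).
\]
We write $\log$ for the logarithm in base $2$. Entropy and mutual information are measured with the natural logarithm, and $0\ln 0=0$. We use the concavity of entropy and the chain rule for mutual information (see~\cite{CT06}).

\subsection{Reduction to Simple Labellings}

Given any temporal graph, keep one label on each edge and order the edges by label, breaking ties arbitrarily. A journey for this ordering is a path with non-decreasing labels in the original graph. Our bounds therefore hold in all temporal graphs if equal consecutive labels are allowed. If they are forbidden, some assumption is necessary, since all labels could be equal. From now on $\G$ is simple.

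\subsection{The Pedestrian Technique}

We recall a proof of the square-root bound, as it shows where the obstacle lies. The argument for trails is due to Friedgut (see~\cite{Win08}), and it was adapted to paths in~\cite{LL16,DMPRT16}.

Put a pedestrian on each vertex and call the edges in order. When an edge is called, the pedestrians at its endpoints change places, unless one of them would return to a vertex that it has visited. Every pedestrian follows a journey, so there are at most $nL/2$ exchanges. A pedestrian who has made $j$ moves can refuse at most $j$ edges before moving again, so it refuses at most $L(L+1)/2$ edges in all. Hence $m\le nL/2+nL(L+1)/2$, that is, $d\le L(L+2)$.

The bound is quadratic because one exchange can replace the whole set of visited vertices held at a vertex, while adding only one edge to the journey. In the next sections, this set is replaced by a distribution whose changes can be paid for.

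\section{Piles and Delegations}
\label{sec:delegation}

A \emph{pile} at a vertex $v$ is a finitely supported probability distribution on sequences of vertices that end at $v$. Consider an edge $\{u,v\}$, a pile $a$ at $u$, and a pile $b$ at $v$. A sequence of $a$ is \emph{blocked} if it contains $v$, and a sequence of $b$ is blocked if it contains $u$. The \emph{blocked masses} $\beta_a$ and $\beta_b$ are the probabilities of these two events.

A \emph{delegation} between $a$ and $b$ is a pair of non-negative measures $\alpha\le a$ and $\gamma\le b$ that have the same total mass and give no mass to blocked sequences. This total mass is the \emph{size} of the delegation. Its \emph{outcome} is the pair of probability distributions
\[
\tilde a=a-\alpha+\gamma,\qquad \tilde b=b+\alpha-\gamma .
\]
The sequences that change sides will then be extended by their new vertex. We treat this extension as a separate step.

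We would like a delegation to bring $a[z]$ and $b[z]$ no further apart, for every $z$. Exchanging equal amounts of unblocked mass at random does not ensure this, because being unblocked may be correlated with having prefix $z$. The remedy is to pair the sequences first and to discard the blocked pairs afterwards. The pairing is an optimal transport on the tree of prefixes, and the next lemma is the usual uncrossing argument for such transports.

\begin{lemma}
\label{lem:coupling}
Any two piles $a$ and $b$ have a coupling $\pi$, on pairs $(P,Q)$, such that for every sequence $z$ at least one of the events $\{z\preceq P,\ z\not\preceq Q\}$ and $\{z\not\preceq P,\ z\preceq Q\}$ has probability zero.
\end{lemma}

\begin{proof}
Let $\kappa(P,Q)$ be the number of entries in the longest common prefix of $P$ and $Q$. Choose a coupling $\pi$ that maximizes the expectation of $\kappa$. Suppose that its support contains a pair $(P,Q)$ of the first event and a pair $(P',Q')$ of the second. Then $\kappa(P,Q)=\kappa(z,Q)$ and $\kappa(P',Q')=\kappa(P',z)$, and both numbers are smaller than $|z|$. Now $\kappa(P,Q')\ge|z|$ exceeds the larger of the two, and $\kappa(P',Q)$ is at least the smaller. Moving a little mass from $(P,Q)$ and $(P',Q')$ to $(P,Q')$ and $(P',Q)$ gives a better coupling, a contradiction.
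\end{proof}

\begin{lemma}[Levelling delegation]
\label{lem:level}
There is a delegation between $a$ and $b$ of size at least $1-\beta_a-\beta_b$ such that, for every sequence $z$ and every convex function $F$ on $[0,1]$,
\[
F(\tilde a[z])+F(\tilde b[z])\le F(a[z])+F(b[z]).
\]
\end{lemma}

\begin{proof}
Restrict the coupling of Lemma~\ref{lem:coupling} to the pairs in which neither sequence is blocked, and let $\alpha$ and $\gamma$ be the marginals of this restriction. Their mass is at least $1-\beta_a-\beta_b$.

Fix $z$. By symmetry, assume that the second event of Lemma~\ref{lem:coupling} has probability zero. The first then has probability $a[z]-b[z]$, and $\alpha[z]-\gamma[z]$ is the part of this probability that survives the restriction. Thus $0\le\alpha[z]-\gamma[z]\le a[z]-b[z]$. It follows that $\tilde a[z]$ and $\tilde b[z]$ lie between $b[z]$ and $a[z]$ and have the same sum as these two numbers. The inequality follows by convexity.
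\end{proof}

\section{The Layering Technique}
\label{sec:layers}

By Lemma~\ref{lem:level}, the mass carrying a given prefix never becomes more concentrated. It could nevertheless travel without spreading, and arrive at each neighbour of a visited vertex just in time to be blocked. To prevent this, each vertex sets some of its piles aside for periods of doubling length.

\subsection{The Layered Process}

Let $k=\lceil\log d\rceil$. For each vertex $v$, let $c_v=\max\{1,\lceil\deg(v)/d\rceil\}$, so that
\begin{equation}
\label{eq:capacity}
\deg(v)\le d\,c_v\qquad\text{and}\qquad\sum_{v\in V}c_v\le 2n .
\end{equation}
List the edges of $v$ by increasing label and cut the list into consecutive \emph{batches} of $c_v$ edges, the last of which may be shorter. Number the batches from $0$. There are at most $\lceil d\rceil\le 2^k$ of them. For an integer $t\ge1$, let $2^{\nu(t)}$ be the largest power of two dividing $t$, and let $t^-=t-2^{\nu(t)}$. If $t$ is the number of a batch, then $\nu(t)\le k-1$.

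Vertex $v$ has $k+1$ \emph{layers}, numbered from $0$ to $k$, each made of $c_v$ piles. Initially, all these piles are equal to the distribution $s_v^0$ concentrated on the journey $(v)$. The edges are processed in order of their labels, with ties broken arbitrarily, using two operations.

\begin{description}
\item[Pooling.] Just before the first edge of batch $t\ge1$ of $v$ is processed, all the piles in layers $0,\dots,\nu(t)+1$ of $v$ are replaced by their average. This average is denoted by $s_v^t$.
\item[Delegating.] At each vertex, the $i$th edge of a batch uses the $i$th pile of layer $0$. To process $\{u,v\}$, apply Lemma~\ref{lem:level} to the two piles that it uses. Then append $v$ to the journeys that moved to $v$, and $u$ to those that moved to $u$.
\end{description}

A journey that moves is not blocked, and its last edge, if any, is adjacent to $\{u,v\}$ and was processed earlier. Hence every pile at $v$ remains a distribution on journeys ending at $v$.

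\begin{lemma}
\label{lem:memory}
When an edge of batch $t$ of $v$ is processed, the pile that it uses at $v$ equals $s_v^t$. For $t\ge1$, one of the piles averaged to form $s_v^t$ equals $s_v^{t^-}$.
\end{lemma}

\begin{proof}
The first claim holds because layer $0$ takes part in every pooling and the edges of a batch use different piles. Layer $\nu(t)+1$ is modified only by the poolings whose number is a multiple of $2^{\nu(t)}$. The last such multiple before $t$ is $t^-$, so the piles of this layer still equal $s_v^{t^-}$ when pooling $t$ begins. This includes the case $t^-=0$.
\end{proof}

\subsection{Bounding the Blocked Mass}

The progress made by a pooling is measured with the following convex function, a shifted form of negative entropy.

\begin{lemma}
\label{lem:pool}
Let $\eta>0$ and $F(y)=\int_0^y\ln(1+s/\eta)\,ds$. If $y_1,\dots,y_r\ge0$ have average $\bar y$, then
\[
\sum_{i=1}^r F(y_i)-rF(\bar y)\ \ge\ \sum_{i=1}^r\bigl(\sqrt{y_i+\eta}-\sqrt{\bar y+\eta}\bigr)^2 .
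\]
\end{lemma}

\begin{proof}
Put $X=y_i+\eta$ and $Y=\bar y+\eta$. Since $\ln(X/Y)=-2\ln\sqrt{Y/X}\ge2(1-\sqrt{Y/X})$, we have
\[
F(y_i)-F(\bar y)-F'(\bar y)(y_i-\bar y)=X\ln(X/Y)-X+Y\ge(\sqrt X-\sqrt Y)^2 .
\]
The linear terms cancel when we sum over $i$.
\end{proof}

For a journey $z$, consider the sum of $p[z]$ over all the piles $p$ of the graph. If $z$ has length zero, this sum never changes. Otherwise it is zero until the last edge of $z$ is processed, and it never changes afterwards. We denote its final value by $M(z)$. The next lemma says that the neighbours of the last vertex of $z$, taken together, see little more than this mass.

\begin{lemma}
\label{lem:return}
For every journey $z$ with last vertex $x$,
\[
\sum_{v\in N(x)}\max_t\, s_v^t[z]\ \le\ \bigl(1+2k\ln(1+d)\bigr)M(z).
\]
\end{lemma}

\begin{proof}
We may assume that $M(z)>0$ and $\deg(x)\ge1$. If $z=(x)$, say that $z$ is \emph{released} at the start of the process. Otherwise, the mass of $z$ is created in a single pile of layer $0$ at $x$, and this pile is not touched before the next pooling at $x$. Say that $z$ is released at the end of this pooling. If there is no such pooling, the mass never leaves $x$ and there is nothing to prove.

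Until the release, $p[z]=0$ for every pile $p$ outside $x$. At the release, the mass $M(z)$ is divided equally among at least $c_x$ piles, so $p[z]\le M(z)/c_x$ for every pile. Take $\eta=M(z)/\deg(x)$ in Lemma~\ref{lem:pool} and define
\[
\Phi=\sum_{p}F(p[z]),
\]
where the sum is over all piles. We have $0\le F(y)\le y\ln(1+y/\eta)$. By~\eqref{eq:capacity}, the value of $\Phi$ at the release is therefore at most
\[
M(z)\ln\bigl(1+\deg(x)/c_x\bigr)\le M(z)\ln(1+d).
\]

From then on, $\Phi$ never increases. For poolings this follows from Lemma~\ref{lem:pool}, and for delegations from Lemma~\ref{lem:level}. The extension after a delegation does not change any $p[z]$, because the last edge of $z$, if any, has already been processed. Let $R_v$ be the total decrease of $\Phi$ caused by poolings at $v$ after the release. As $\Phi\ge0$,
\begin{equation}
\label{eq:budget}
\sum_{v\in V}R_v\le M(z)\ln(1+d).
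\end{equation}

Now fix $v\in N(x)$ and put $\sigma(t)=\sqrt{s_v^t[z]+\eta}$, so that $\sigma(0)=\sqrt\eta$. If pooling $t$ at $v$ occurs before the release, then $\sigma(t)=\sigma(t^-)=\sqrt\eta$. If it occurs afterwards, it decreases $\Phi$ by at least $(\sigma(t)-\sigma(t^-))^2$, by Lemmas~\ref{lem:memory} and~\ref{lem:pool}. Hence
\[
\sum_{t\ge1}\bigl(\sigma(t)-\sigma(t^-)\bigr)^2\le R_v .
\]
We conclude with the dyadic chaining used in the Rademacher--Menshov inequality (see~\cite{KS89}). The map $t\mapsto t^-$ erases one non-zero binary digit, so it leads from any $t<2^k$ to $0$ in at most $k$ steps. By the Cauchy--Schwarz inequality, $\sigma(t)\le\sqrt\eta+\sqrt{kR_v}$. Squaring gives
\[
s_v^t[z]\le\eta+2kR_v\qquad\text{for every }t.
\]
Sum this over the $\deg(x)$ neighbours of $x$ and apply~\eqref{eq:budget}.
\end{proof}

This is the step in which the order of the graph disappears. A vertex of large degree has many neighbours at which it can block a journey, but it has proportionally many piles, so the journeys that leave it are already spread out. Only a further dilution by a factor of $d$ has to be paid for.

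\begin{theorem}
\label{th:sparse}
Every simple temporal graph of average degree $d\ge2$ has a journey of length $\Omega(d/\log^3d)$. More precisely, with $k=\lceil\log d\rceil$,
\[
L+1\ \ge\ \frac{d}{2(k+1)\bigl(3+4k\ln(1+d)\bigr)} .
\]
\end{theorem}

\begin{proof}
Let $W=\sum_zM(z)$, where $z$ ranges over all journeys. A journey has as many non-empty prefixes as vertices. Thus $W$ is the sum, over the final piles, of the expected number of vertices in a journey. By~\eqref{eq:capacity} there are at most $2n(k+1)$ piles, so
\[
W\le 2n(k+1)(L+1).
\]

For an edge $\{v,x\}$, let $\beta(v,x)$ be the blocked mass on the side of $v$ when this edge is processed. Let $B$ be the sum of the $\beta(v,x)$ over all ordered pairs of adjacent vertices. A journey that visits $x$ has exactly one prefix ending at $x$. By Lemma~\ref{lem:memory}, if $\{v,x\}$ belongs to batch $t$ of $v$, then
\[
\beta(v,x)=\sum_{z\text{ ending at }x}s_v^t[z].
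\]
Summing over $x$ and $v$ and applying Lemma~\ref{lem:return}, we get $B\le(1+2k\ln(1+d))W$.

On the other hand, a delegation of size $f$ adds one vertex to journeys of total mass $2f$. By Lemma~\ref{lem:level}, $W\ge2(m-B)$. Therefore
\[
nd=2m\le W+2B\le\bigl(3+4k\ln(1+d)\bigr)\cdot 2n(k+1)(L+1).
\]
This is the stated inequality, and the asymptotic form follows because $L\ge1$.
\end{proof}

In the language of Tur\'an problems for edge-ordered graphs~\cite{GMNPTV23}, this determines the extremal number of the increasing path up to a logarithmic factor in its length.

\begin{corollary}
For $\ell\ge2$, an edge-ordered graph on $n$ vertices with no increasing path of length $\ell$ has $O(n\ell\log^3\ell)$ edges. If $\ell$ divides $n$, it can have $n(\ell-1)/2$ edges.
\end{corollary}

\begin{proof}
If $d\ge 2$, Theorem~\ref{th:sparse} gives $d=O(\ell\log^3d)$, whence $d=O(\ell\log^3\ell)$. For the second claim, take disjoint copies of $K_\ell$.
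\end{proof}

\section{Delegating or Abstaining}
\label{sec:thrifty}

Two of the three logarithms in Theorem~\ref{th:sparse} are due to the layers. In this section we dispense with layers. The endpoints of an edge will instead abstain from any exchange that alters their piles substantially while producing little entropy. This replaces the two logarithms by $\sqrt{\log d}$, at the price of turning the third into $\log n$. The use of entropy as a bounded budget for a sequence of averagings is familiar from the cut-matching game~\cite{KKOV07}.

\subsection{Thrifty Delegations}

In this subsection, $a$ and $b$ are piles at the two ends of an edge, and all their sequences have the same number $\ell\ge1$ of entries. Their supports are disjoint, since the last entries differ. For a distribution $\mu$ on such sequences, let
\[
H_r(\mu)=-\sum_{|z|=r}\mu[z]\ln\mu[z]\qquad\text{and}\qquad H(\mu)=\sum_{r=1}^{\ell}H_r(\mu).
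\]
For a delegation $(\alpha,\gamma)$ with outcome $(\tilde a,\tilde b)$, define
\[
\cost=\sum_z\bigl|\alpha[z]-\gamma[z]\bigr|,\qquad
\gain=H(\tilde a)+H(\tilde b)-H(a)-H(b).
\]
We look for a delegation of constant size whose cost is not much larger than its gain. It will be a sum of local delegations, each acting on the sequences with a given prefix.

Let $a'$ and $b'$ be the restrictions of $a$ and $b$ to unblocked sequences. The \emph{overlap} of a sequence $y$ (possibly empty) is
\[
\omega(y)=\frac{a'[y]\,b'[y]}{a'[y]+b'[y]},
\]
where, here and below, a fraction with zero denominator is read as $0$. Note that $\omega(y)\le\min\{a'[y],b'[y]\}$. If $\omega(y)>0$, let $A_y$ and $B_y$ be the probability distributions obtained by conditioning $a'$ and $b'$ on the prefix $y$. The \emph{local delegation at $y$} is
\[
\bigl(\tfrac12\omega(y)A_y,\ \tfrac12\omega(y)B_y\bigr).
\]
It has size $\omega(y)/2$, and it changes $a[z]$ and $b[z]$ only when $y$ is a proper prefix of $z$. We denote its cost and gain by $\cost(y)$ and $\gain(y)$.

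Two quantities govern this delegation. For $|y|<r\le\ell$, the first is the triangular discrimination
\[
\Delta_r(y)=\sum_{|z|=r}\frac{(A_y[z]-B_y[z])^2}{A_y[z]+B_y[z]},
\]
which is non-decreasing in $r$ by the Cauchy--Schwarz inequality. The second measures the bias caused by excluding blocked sequences. For a random sequence, let $Z_r$ be its prefix with $r$ entries and let $X$ indicate whether it is blocked. Writing $I_a$ and $I_b$ for mutual information under $a$ and $b$, we put
\[
I_r(y)=a[y]\,I_a(X;Z_r\mid Z_{|y|}=y)+b[y]\,I_b(X;Z_r\mid Z_{|y|}=y).
\]
This is defined and non-negative for every $y$, a term with zero coefficient being omitted.

\begin{lemma}
\label{lem:local}
If $\omega(y)>0$, then the following hold, with $r$ ranging over $|y|<r\le\ell$.
\begin{enumerate}
\item $\cost(y)\le\omega(y)\sum_r\sqrt{\Delta_r(y)/2}$.
\item $\gain(y)\ge\sum_r\bigl(\omega(y)\Delta_r(y)/2-I_r(y)\bigr)$.
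\item For each $r$, we have $\omega(y)-\sum_{z\succeq y,\,|z|=r}\omega(z)\le\omega(y)\Delta_r(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\omega$, $A$, $B$ for $\omega(y)$, $A_y$, $B_y$, and let $s=a'[y]$ and $t=b'[y]$.
\begin{enumerate}
\item The prefixes with $r$ entries contribute $\frac\omega2\sum_{|z|=r}|A[z]-B[z]|$ to the cost. By the Cauchy--Schwarz inequality, this is at most $\frac\omega2\sqrt{2\Delta_r(y)}$.

\item Let $C=(A+B)/2$. On the sequences with prefix $y$, write $a=sA+s^*A^*$, where $s^*=a[y]-s$ and $A^*$ is a probability distribution on blocked sequences (omitted if $s^*=0$). On the same sequences,
\[
\tilde a=(s-\omega)A+\omega C+s^*A^*,
\]
and $\tilde a[y]=a[y]$. The definition of mutual information and the concavity of entropy give, respectively,
\begin{align*}
a[y]\,H_r(a(\cdot\mid y))&=sH_r(A)+s^*H_r(A^*)+a[y]\,I_a(X;Z_r\mid Z_{|y|}=y),\\
a[y]\,H_r(\tilde a(\cdot\mid y))&\ge(s-\omega)H_r(A)+\omega H_r(C)+s^*H_r(A^*).
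\end{align*}
The second left-hand side minus the first is $H_r(\tilde a)-H_r(a)$. Adding the corresponding estimate for $b$, we see that the prefixes with $r$ entries contribute at least
\[
\omega\bigl(2H_r(C)-H_r(A)-H_r(B)\bigr)-I_r(y)
\]
to the gain. The bracket is at least $\Delta_r(y)/2$, a known inequality~\cite{Top00}. Indeed, with $\theta_z=(A[z]-B[z])/(A[z]+B[z])$, it equals
\[
\sum_{|z|=r}C[z]\bigl((1+\theta_z)\ln(1+\theta_z)+(1-\theta_z)\ln(1-\theta_z)\bigr)\ge\sum_{|z|=r}C[z]\,\theta_z^2=\frac{\Delta_r(y)}2 .
\]

\item For $z\succeq y$ we have $a'[z]=sA[z]$ and $b'[z]=tB[z]$. Reducing to a common denominator shows that
\[
\omega\cdot\frac{tA[z]+sB[z]}{s+t}-\omega(z)=\omega^2\cdot\frac{(A[z]-B[z])^2}{sA[z]+tB[z]} .
\]
Sum over the $z\succeq y$ with $|z|=r$. The first terms add up to $\omega$. The right-hand sides add up to at most $\omega\Delta_r(y)$, because $s,t\ge\omega$.\qedhere
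\end{enumerate}
\end{proof}

We now descend the tree of prefixes, halving the number of remaining entries at each step, and delegate at the first prefix where it pays to do so. By Lemma~\ref{lem:local}, little overlap is lost at the prefixes where we abstain. Since no overlap is left at the bottom of the tree, most of it must be used on the way.

\begin{lemma}[Thrifty delegation]
\label{lem:thrifty}
If $\beta_a,\beta_b\le10^{-4}$, then there is a delegation between $a$ and $b$ of size at least $1/8$ with $\cost\le4\sqrt{\log(2\ell)}\cdot\gain$.
\end{lemma}

\begin{proof}
Let $J=\lfloor\log\ell\rfloor+1\le\log(2\ell)$ and $\delta=1/(4\sqrt J)$. For $0\le j\le J$, put $h_j=\lfloor\ell/2^j\rfloor$ and $r_j=\ell-h_j$. Then $0=r_0<r_1<\dots<r_J=\ell$. A \emph{checkpoint of level $j$} is a sequence $y$ with $|y|=r_j$ and $\omega(y)>0$. There is none of level $J$, since the supports of $a$ and $b$ are disjoint.

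Call a checkpoint $y$ \emph{profitable} if $\gain(y)\ge\delta\cost(y)$. Let $Y$ be the set of profitable checkpoints that have no profitable checkpoint as a proper prefix. Our delegation is the sum of the local delegations at the members of $Y$. No member of $Y$ is a prefix of another, so these delegations move disjoint sets of sequences and alter disjoint sets of prefixes. Their sizes, costs, and gains therefore add up, and the total gain is at least $\delta$ times the total cost. It remains to prove that $\sum_{y\in Y}\omega(y)\ge1/4$.

Let $y$ be a checkpoint of level $j$ that is not profitable. We use Lemma~\ref{lem:local}.1, Lemma~\ref{lem:local}.2, and the inequality $\delta\sqrt{\Delta/2}\le\Delta/4+\delta^2/2$. They give
\[
\sum_{r>r_j}\Bigl(\frac{\omega(y)\Delta_r(y)}2-I_r(y)\Bigr)\le\omega(y)\sum_{r>r_j}\Bigl(\frac{\Delta_r(y)}4+\frac{\delta^2}2\Bigr),
\]
that is,
\[
\omega(y)\sum_{r>r_j}\Delta_r(y)\le2h_j\delta^2\omega(y)+4\sum_{r>r_j}I_r(y).
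\]
The sum on the left has $h_{j+1}+1\ge h_j/2$ terms with $r\ge r_{j+1}$, each at least $\Delta_{r_{j+1}}(y)$. By Lemma~\ref{lem:local}.3,
\begin{equation}
\label{eq:loss}
\omega(y)-\sum_{z\succeq y,\ |z|=r_{j+1}}\omega(z)\ \le\ 4\delta^2\omega(y)+\frac8{h_j}\sum_{r>r_j}I_r(y).
\end{equation}

Sum~\eqref{eq:loss} over all checkpoints that have no prefix in $Y$. The left-hand sides telescope to $\omega(\varnothing)-\sum_{y\in Y}\omega(y)$, where $\varnothing$ is the empty sequence. On the right, $\omega(y)\le(a'[y]+b'[y])/4$, so the overlaps at one level add up to at most $1/2$. The first terms thus contribute at most $2\delta^2J=1/8$.

For the second terms, let $\varphi(r)=I_a(X;Z_r)+I_b(X;Z_r)$. This function is non-decreasing, and $\varphi(0)=0$. By the chain rule, $\sum_{|y|=r_j}I_r(y)=\varphi(r)-\varphi(r_j)$. The second terms thus contribute at most
\[
8\sum_{j<J}\frac1{h_j}\sum_{r>r_j}\bigl(\varphi(r)-\varphi(r_j)\bigr)
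=8\sum_{i=1}^{\ell}\bigl(\varphi(i)-\varphi(i-1)\bigr)\sum_{j:\,r_j<i}\frac{\ell-i+1}{h_j}\ \le\ 16\,\varphi(\ell).
\]
Here the innermost sum is at most $2$, because $r_j<i$ means $h_j\ge\ell-i+1$, and $h_{j+1}\le h_j/2$.

Finally, $\varphi(\ell)$ is at most twice the entropy of a coin with bias $10^{-4}$, so $\varphi(\ell)<0.0021$. Also $\omega(\varnothing)\ge(1-10^{-4})/2>0.49$. Hence $\sum_{y\in Y}\omega(y)>0.49-0.125-0.034>1/4$.
\end{proof}

\subsection{Delegating in Rounds}

Lemma~\ref{lem:thrifty} requires sequences with the same number of entries. We obtain them by working in rounds and recording a vertex in every round, even when no move is made. An \emph{itinerary} is a sequence of vertices that becomes a journey when each run of equal consecutive entries is reduced to one entry. Put
\[
D=\bigl\lceil4\cdot10^6\,\sqrt{\log d}\;\ln n\bigr\rceil\qquad\text{and}\qquad T=\lfloor d/(4D)\rfloor,
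\]
and assume for now that $T\ge1$.

This time, the edges of each vertex are cut, in increasing order, into batches of $D$ edges. The batches are numbered from $0$ and the last may be shorter. For each batch $s$ of each vertex $v$ we create one pile at $v$, named $(v,s)$ and initially concentrated on $(v)$. Since $d\ge4D$, the number $K$ of piles satisfies
\begin{equation}
\label{eq:piles}
K\le2m/D+n\le3m/D\qquad\text{and}\qquad K\le 2m\le n^2 .
\end{equation}

There are $T$ rounds, numbered from $0$. In round $i$, pile $(v,s)$ is \emph{in charge} of the edges in batch $s+i$ of $v$, if this batch exists. An edge is \emph{open} in round $i$ if some pile is in charge of it at each endpoint, in which case these two piles are unique. An open edge is \emph{usable} if both blocked masses are at most $10^{-4}$ at the start of the round. A round has two steps.

\begin{enumerate}
\item For each usable edge, take the delegation $(\alpha,\gamma)$ given by Lemma~\ref{lem:thrifty} for its two piles. Perform all the scaled delegations $(\alpha/D,\gamma/D)$ simultaneously. This is possible because a pile is in charge of at most $D$ edges.
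\item Append to every sequence the vertex at which it is now held.
\end{enumerate}

\begin{lemma}
\label{lem:itinerary}
After $i$ rounds, every sequence in pile $(v,s)$ is an itinerary with $i+1$ entries ending at $v$. The last edge of its journey, if any, belongs to a batch of $v$ numbered less than $s+i$.
\end{lemma}

\begin{proof}
We use induction on $i$. The claim holds initially and is preserved for a sequence that does not move. Suppose that a sequence moves from $(u,s')$ to $(v,s)$ in round $i$. It is not blocked, so it does not contain $v$. The edge $\{u,v\}$ belongs to batch $s'+i$ of $u$, so its label exceeds that of the previous edge of the journey. It also belongs to batch $s+i$ of $v$, and $s+i<s+(i+1)$.
\end{proof}

In the next two lemmas, a sum over $(i,e)$ ranges over the rounds $i$ and the edges $e$ usable in round $i$. The cost and gain are those of the delegation before scaling.

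\begin{lemma}
\label{lem:entropy}
We have $\frac1D\sum_{(i,e)}\gain(i,e)\le K(T+1)\ln K$.
\end{lemma}

\begin{proof}
For a non-empty sequence $z$, let $M(z)=\sum_pp[z]$, where $p$ ranges over the current piles. Define
\[
\Psi=\sum_z\sum_pp[z]\ln\frac{M(z)}{p[z]}=\sum_pH(p)+\sum_zM(z)\ln M(z).
\]
In the first expression, the contribution of $z$ is $M(z)$ times the entropy of a distribution on $K$ piles, so it lies between $0$ and $M(z)\ln K$. Hence $\Psi\ge0$ at the start and $\Psi\le K(T+1)\ln K$ at the end.

The first step of a round does not change any $M(z)$. It replaces each pile by the average of $D$ distributions: the outcome of the unscaled delegation for each of its usable edges, and copies of the pile itself for the rest. By the concavity of $H$, this increases $\Psi$ by at least $\frac1D\sum_e\gain(i,e)$. The second step leaves the contributions of the existing prefixes unchanged and adds non-negative contributions for the new ones.
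\end{proof}

\begin{lemma}
\label{lem:usable}
There are at least $mT/4$ pairs $(i,e)$ such that $e$ is usable in round $i$.
\end{lemma}

\begin{proof}
An edge that is not open in round $i$ lies in one of the first $i$ batches of an endpoint. There are at most $nTD\le nd/4=m/2$ such edges. So there are at least $mT/2$ pairs made of a round and an edge open in that round. Let $B$ be the sum of the two blocked masses over all these pairs.

Consider a pile $p$ at $v$ and a vertex $x\ne v$. Let $q_p(x)$ be the mass of the sequences in $p$ that contain $x$. It is initially zero, and the second step of a round does not affect it. Moreover, $q_p(x)$ is the sum of $p[z]$ over the sequences $z$ that contain $x$ in their last position and nowhere else. Each $z$ is counted for at most one $x$. In round $i$, the absolute changes of $q_p(x)$, summed over $x\neq v$, are therefore at most $\frac1D\sum_e\cost(i,e)$, where $e$ ranges over the usable edges in the charge of $p$.

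Pile $p$ is in charge of the edge $\{v,x\}$ in at most one round. Its blocked mass for this edge is the value of $q_p(x)$ at that time, which is at most the sum of all the absolute changes of $q_p(x)$. Each delegation involves two piles. Using Lemma~\ref{lem:thrifty} with $2\ell\le2T\le d$, then Lemma~\ref{lem:entropy} and~\eqref{eq:piles}, we obtain
\[
B\le\frac2D\sum_{(i,e)}\cost(i,e)\le8\sqrt{\log d}\cdot K(T+1)\ln K\le\frac{96\sqrt{\log d}\,\ln n}{D}\,mT\le10^{-4}\cdot\frac{mT}4 .
\]
An open edge that is not usable contributes more than $10^{-4}$ to $B$, so this happens for at most $mT/4$ pairs.
\end{proof}

\begin{theorem}
\label{th:dense}
Every simple temporal graph with $n$ vertices and average degree $d\ge2$ has a journey of length $\Omega\bigl(d/(\log n\sqrt{\log d})\bigr)$. In particular, every ordering of the edges of $K_n$ contains an increasing path of length $\Omega(n/\log^{3/2}n)$.
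\end{theorem}

\begin{proof}
We show that $L\ge d/(384D)$. If $T=0$, then $d<4D$ and a single edge suffices. Otherwise, run the $T$ rounds. Each usable pair $(i,e)$ moves a mass of at least $1/(8D)$ in each direction, and every move adds an edge to a journey (Lemma~\ref{lem:itinerary}). By Lemma~\ref{lem:usable}, the expected lengths of the journeys in the final piles add up to at least $mT/(16D)$. There are at most $3m/D$ piles, so $L\ge T/48$. Finally, $T\ge d/(8D)$ because $T\ge1$.
\end{proof}

\section{Open Questions}
\label{sec:open}

Let $f(d)$ be the largest length of a journey that is guaranteed in every simple temporal graph of average degree at least $d$. Theorem~\ref{th:sparse} shows that $f(d)=d^{1-o(1)}$, but leaves a polylogarithmic factor undetermined.

\begin{question}
What is the order of magnitude of $d/f(d)$?
\end{question}

Our bound is better for cliques than for arbitrary graphs. The proof of Lemma~\ref{lem:return} uses a different convex function for each prefix, which levelling delegations permit. The proof of Lemma~\ref{lem:thrifty} needs the unmodified entropy of every prefix, and we do not know how to combine the two.

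\begin{question}
Among the graphs of a given average degree, are cliques the worst case up to a constant factor? As a first step, is $f(d)=\Omega(d/\log^{3/2}d)$?
\end{question}

Finally, the piles may have exponentially large supports, so our proofs do not directly give efficient algorithms.

\begin{question}
Can a journey of length $d/\log^{O(1)}d$ always be found in polynomial time?
\end{question}

\section{Concluding remarks}
\label{sec:conclusion}

We have shown that the average degree alone forces a journey of nearly proportional length, whatever the labels and however large the graph. The argument refines the pedestrian technique by letting vertices delegate fractions of their journeys. The cost of avoiding visited vertices is then charged to the spreading of each prefix, which is limited by a logarithm.

Lemma~\ref{lem:level} makes no use of the reason for which a sequence is blocked. It may therefore apply to other problems in which a walk must obey a constraint that depends on its whole past.

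\end{document}
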